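\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Corr}{\operatorname{Corr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ov}{\overline}
\newcommand{\D}{\Delta}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\begin{center}
{\large\bf The Cube-Root Law for Linear Systems with General Noise}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the one-dimensional linear system in which mass is passed to the right at unit rate and is multiplied, at Poisson times, by independent random factors. The law of the factors is arbitrary, provided it is supported in a compact subset of $(0,\infty)$. We determine, up to constants, the fluctuations of the logarithm of the population along every space-time ray, in terms of the growth profile of the system. It follows that the variance at distance $n$ is at least of order $n^{2/3}$ along almost every ray, is at most of that order for almost every slope of the profile, and is exactly of that order in a power mean over rays. We use no exact formula, invariant measure or shear symmetry, and we assume nothing about the profile. The proof rests on an identity between the variance and the meeting probability of two replicas.
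\end{abstract}

\tableofcontents

\section{Introduction}
Let $\N^*=\{1,2,\dots\}$. For a random variable $\xi$ we put $\ov{\xi}=\xi-E\xi$ and $\|\xi\|_p=E[|\xi|^p]^{1/p}$. The letters $c,C$ denote positive non-random constants, which may change from line to line, and $A\asymp B$ means $cB\le A\le CB$.

\medskip
A linear system is a family of non-negative populations on a lattice which evolves by random linear maps \cite[Chapter IX]{Lig85}. For a large class of such systems, Nagahata and Yoshida \cite{NY10} proved that, on survival, the population grows more slowly than its mean exactly when the replica overlap has an infinite time integral. This is always the case in dimension one. Their theorem tells when the noise controls the growth, and the next question is how large its effect is. In dimension one, the prediction of Kardar, Parisi and Zhang \cite{KPZ86} is that, whatever the law of the noise,
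\begin{description}
\item[i)] the logarithm of the population at distance $n$ fluctuates on the scale $n^{1/3}$;
\item[ii)] these fluctuations are correlated over distances of order $n^{2/3}$.
\end{description}

These exponents have been established for models with exact formulas or explicit invariant measures, e.g., \cite{Jo00,BCS06,BQS11,LNS23}. The closest such result is that of Sepp\"al\"ainen and Valk\'o \cite{SV10} on the Brownian polymer of O'Connell and Yor \cite{OY01}. Much less is available for a general law of the noise. In first-passage percolation and for lattice polymers, the classical lower bounds on the variance are $\ln n$, and $n^{1/4}$ in directions of curvature \cite{NP95,Pi97}. The classical upper bound is $n/\ln n$ \cite{BKS03,AZ13}. It has recently been improved to $n^{1-\varepsilon}$ for rotation invariant models \cite{BSS26,AB26}. A standing obstacle is that the curvature of the limit shape is unknown, although its strict convexity and differentiability have now been obtained for some planar models \cite{OAI26,JRS26}.

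In this paper we treat a totally asymmetric linear system with an arbitrary bounded noise. We show that the variance and the correlation length have the same order, and we identify this order along every ray (Theorem \ref{law}). The exponents (i) and (ii) follow, with no hypothesis on the curvature, in the form stated in Theorem \ref{cube}. As in \cite{NY10}, the key quantity is an overlap of two replicas (Theorem \ref{overlap}). Here it is integrated over a time shift between the replicas.

\subsection{The model}
Let $K$ be a random variable such that
\begin{equation}\label{K}
e^{-b}\le K\le e^{b}\ \text{ a.s. for some }b\in(0,\infty),\qquad \sigma^2:=E[(\ln K)^2]>0 .
\end{equation}
Each site $k\in\N^*$ has its own rate-one Poisson clock. When the clock of $k$ rings, the population $\eta_{t,k}$ is multiplied by an independent copy of $K$. Between these updates,
\begin{equation}\label{ode}
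\frac{d}{dt}\eta_{t,k}=\eta_{t,k-1},\qquad k\in\N^*,\quad \eta_{t,0}:=0 .
\end{equation}
The process starts from a unit mass at the site $1$. A loss term $-\eta_{t,k}$ in (\ref{ode}) would only multiply everything by $e^{-t}$. This is a linear system in the sense of \cite{Lig85}. It differs from those of \cite{NY10} in that the transport is deterministic. It is also the one-sided parabolic Anderson model with compound Poisson noise (cf. \cite{CMS05}). Brownian noise in its place would give the model of \cite{OY01}.

We let the clocks run for all real times. For $n\ge2$ and $x<z$, let $Z(x,z)$ be the population at the site $n$ at time $z$ which descends from a unit mass placed at the site $1$ at time $x$. We set $Z(x,z)=0$ for $x\ge z$, and
\begin{equation}
G(x,z)=\ln Z(x,z),\qquad g_n(t)=E\,G(0,t)=E\ln\eta_{t,n}.
\end{equation}
When $n$ and $t$ are fixed, we also write
\begin{equation}
Y_x=G(x,x+t),\qquad x\in\R .
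\end{equation}
This is a stationary process with $Y_0=\ln\eta_{t,n}$.

\subsection{The growth profile}
The following standard fact is proved in section \ref{sec:law}.
\begin{lemma}\label{profile}
The limit $\gamma(v)=\lim_{n\to\infty}g_n(nv)/n$ exists for every $v>0$. The function $\gamma$ is finite and concave, and $\gamma(v)-\ln v$ is bounded on $(0,1]$.
\end{lemma}
We call $\gamma$ the {\it growth profile}, and we write $\mu$ for the positive measure $-\gamma''$ on $(0,\infty)$. By the last assertion of the lemma, $\mu([a,1])\to\infty$ as $a\searrow0$.

Let $f:(0,\infty)\to\R$ be concave with $f(0+)=-\infty$, and put $f=-\infty$ on $(-\infty,0]$. For $t,s>0$ we define
\begin{equation}\label{R}
\D_f(t,s)=2f(t)-f(t+s)-f(t-s),\qquad R_f(t)=\inf\{s\ge1\,;\ \D_f(t,s)\ge\sqrt{s}\}.
\end{equation}
We apply this to $\gamma_n(t)=n\gamma(t/n)$, and set
\begin{equation}
r_n(v)=R_{\gamma_n}(nv).
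\end{equation}
Thus, unless it equals $1$, the number $r_n(v)$ is the solution $r$ of
\[
n\big[\,2\gamma(v)-\gamma(v+r/n)-\gamma(v-r/n)\,\big]=\sqrt r .
\]

\subsection{Results}
We write $V_n(v)=\Var(\ln\eta_{nv,n})$. Our main result is the following.
\begin{theorem}\label{cube}
Assume only (\ref{K}).
\begin{description}
\item[a)] Let $J\subset(0,\infty)$ be a compact interval on which $\gamma$ is not affine, for example $J=[a,1]$ with $a$ small. Then, for large $n$,
\begin{equation}\label{mean}
\Big(\int_J V_n(v)^{-3/2}\,dv\Big)^{-2/3}\asymp n^{2/3}.
\end{equation}
\item[b)] For Lebesgue-almost every $v>0$, $\ \liminf_{n\to\infty}n^{-2/3}V_n(v)>0$.
\item[c)] For $\mu$-almost every $v>0$, $\ \limsup_{n\to\infty}n^{-2/3}V_n(v)<\infty$.
\item[d)] If $\gamma''(v)$ exists and belongs to $(-\infty,0)$, then $V_n(v)\asymp n^{2/3}$ for large $n$.
\end{description}
\end{theorem}
We deduce this from a description of the fluctuations which is valid along every ray.
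\begin{theorem}\label{law}
Let $J\subset(0,\infty)$ be a compact interval. The following hold for all large $n$, uniformly in $v\in J$, with $t=nv$ and $r=r_n(v)$.
\begin{description}
\item[a)] $V_n(v)\asymp r$, and $\|\ln\eta_{t,n}-n\gamma(v)\|_p\le C_p\sqrt r$ for every $p<\infty$.
\item[b)] $\displaystyle\sup_{m\in\R}P\big(|\ln\eta_{t,n}-m|\le L\big)\le CL/\sqrt r$ for every $L\ge1$.
\item[c)] $1-Cs/r\le\Corr(Y_0,Y_s)\le Cr/s$ for every $s>0$.
\end{description}
\end{theorem}
By part (c), the correlation length has the order of the variance. Hence Theorem \ref{cube} yields the prediction (ii) together with (i). By part (b), the lower bounds on the variance are not caused by rare events.

Both theorems come from a relation between covariances and replicas. We set
\begin{equation}\label{Q}
e^{-Q_s}=\frac{Z(0,t+s)\,Z(s,t)}{Z(0,t)\,Z(s,t+s)},\qquad s>0 .
\end{equation}
We will see in section \ref{sec:paths} that this is the probability, given the noise, that an ancestral line of $Z(0,t)$ meets an independent ancestral line of $Z(s,t+s)$.
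\begin{theorem}\label{overlap}
For all $n\ge2$, $t>0$ and $s\ge0$,
\[
e^{-2b}\sigma^2\int_s^\infty E[e^{-Q_x}]\,dx\ \le\ \Cov(Y_0,Y_s)\ \le\ e^{2b}\sigma^2\int_s^\infty E[e^{-Q_x}]\,dx .
\]
\end{theorem}
The proof is an integration by parts with respect to a time shift of the noise. Gu and Quastel \cite{GQ24} used a Gaussian integration by parts of this kind, together with a cancellation after two paths meet, to show that white noise is invariant for the stochastic Burgers equation. For Poisson noise the integration by parts has no closed form. We show that it produces the area enclosed by a plane curve, and that total positivity gives this area a sign. We then pass from the identity to tail and density bounds in the spirit of Stein's method, as in \cite{Ch07,NV09}.

\medskip\noindent{\bf Remarks:}
{\bf 1)} The exponent $-3/2$ in (\ref{mean}) is the natural one. Theorem \ref{law} says roughly that $nV_n(v)^{-3/2}$ is the density of $\mu$ near $v$ at the scale $r_n(v)/n$. The integral of this density is controlled even when the density itself is not.

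\noindent{\bf 2)} We do not prove that $\gamma''(v)\in(-\infty,0)$ at any $v$. If $\mu$ were purely singular, then (b) and (c) of Theorem \ref{cube} might concern disjoint sets of rays. The bound $V_n(v)\asymp n^{2/3}$ for \emph{every} $v$ therefore remains open, and Theorem \ref{law} reduces it to a property of $\gamma$. We do not obtain a limit law either. The proof uses that the transport is one-sided.

\noindent{\bf 3)} The relation $\chi=2\xi-1$ between the two exponents is known under hypotheses on their existence \cite{Ch13,AD13}. Theorem \ref{law} contains an unconditional form of it, together with the second relation $\xi=2\chi$.

\subsection{Path description of the process}\label{sec:paths}
Let $\nu$ be the law of $\ln K$. The updates form a Poisson process of points $(k,u,w)$ (site, time, logarithm of the factor) in $\N^*\times\R\times[-b,b]$, with intensity $du\,\nu(dw)$ at each site. Let $X_k(x,z]$ be the sum of the marks $w$ at the site $k$ with $u\in(x,z]$. For $j\le k$, we define
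\begin{equation}\label{FK}
Z_{j,k}(x,z)=\int_{x=a_{j-1}<a_j<\dots<a_k=z}\exp\Big(\sum_{i=j}^kX_i(a_{i-1},a_i]\Big)\,da_j\cdots da_{k-1}.
\end{equation}
Solving (\ref{ode}) site by site gives $Z=Z_{1,n}$. The difference between $G(x,z)$ and $\ln\frac{(z-x)^{n-1}}{(n-1)!}$ is at most $b$ times the number of updates at the sites $1,\dots,n$ during $(x,z]$. In particular, $G(x,z)$ has all moments and $g_n(0+)=-\infty$.

Normalizing the integrand in (\ref{FK}) gives the law of a random sequence $(a_0,\dots,a_n)$, which we call the {\it path} from $x$ to $z$. It stays at the site $k$ during $(a_{k-1},a_k]$. We write $\mathbf P$ and $\mathbf E$ for the law and expectation of independent paths, given the noise. Two paths $a$ and $a'$ {\it overlap} at $k$ on the event
\[
O_k=\{a_{k-1}\vee a'_{k-1}<a_k\wedge a'_k\},
\]
and they {\it meet} if they overlap at some site. Outside $O_k$, the differences $a'_{k-1}-a_{k-1}$ and $a'_k-a_k$ have the same sign. On $O_k$, exchanging $a_k$ and $a'_k$ does not change the total noise collected at $k$.

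Let $a$ go from $y$ to $y'$ and $a'$ from $x$ to $x'$, where $y<x$ and $y'\le x'$. Exchange the two paths after their first overlap, as in Karlin and McGregor \cite{KM59}. This maps the meeting pairs onto all pairs from $y$ to $x'$ and from $x$ to $y'$, and it preserves the weights. Therefore,
\begin{equation}\label{KM}
\mathbf P(a\text{ and }a'\text{ meet})=\frac{Z(y,x')Z(x,y')}{Z(y,y')Z(x,x')}\le1 .
\end{equation}
This explains (\ref{Q}). The inequality in (\ref{KM}) holds for every $Z_{j,k}$, for the same reason. We have $Q_s=\infty$ for $s\ge t$, while for $s<t$,
\begin{equation}\label{EQ}
Q_s\ge0,\qquad E\,Q_s=\D_{g_n}(t,s).
\end{equation}
It follows that $g_n$ is concave.

\section{Proofs}
In sections \ref{sec:overlap} and \ref{sec:fixed}, the constants depend only on the law of $K$, and on $p$ where it appears. In sections \ref{sec:law} and \ref{sec:cube} they may also depend on the interval $J$.

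\subsection{Proof of Theorem \ref{overlap}}\label{sec:overlap}
All our results rest on the next lemma, whose proof is postponed to section \ref{sec:ibp}.
\begin{lemma}\label{ibp}
Let $n\ge2$ and $t>0$.
\begin{description}
\item[a)] There are random positive measures $\pi_x$ on $[-b,b]^2$, $x>0$, with total masses in $\sigma^2e^{-Q_x}[e^{-2b},e^{2b}]$ and with the following property. If $\Phi\in C^2(\R^2)$ and its derivatives have polynomial growth, then for $r>0$,
\begin{equation}\label{ibpa}
E\,\Phi(Y_0,Y_0)-E\,\Phi(Y_0,Y_r)=\int_0^r E\int\partial_1\partial_2\Phi(Y_0+\alpha,Y_x+\beta)\,\pi_x(d\alpha\,d\beta)\,dx .
\end{equation}
\item[b)] Let $0<r<t$. Then $A_x=G(r,t+x)-G(0,t+x)$ is continuous and non-decreasing in $x\in[0,r]$. If $\varphi\in C^2(\R)$ is non-decreasing and $\varphi'$ has compact support, then
\begin{equation}\label{ibpb}
E\int_0^rA_x\,d\varphi(Y_x)\ \ge\ e^{-2b}\sigma^2\,r\,E\Big[\inf_{|\beta|\le b}\varphi'(Y_0+\beta)\Big].
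\end{equation}
\end{description}
\end{lemma}
{\it Proof of Theorem \ref{overlap}}: For $r\ge t$, the variables $Y_0$ and $Y_r$ are independent and $e^{-Q_r}=0$. Take $\Phi(y_1,y_2)=y_1y_2$ in (\ref{ibpa}), with $r=s$ and with $r=s\vee t$, and subtract. \qed

\subsection{Fluctuations for fixed $n$}\label{sec:fixed}
We first list some properties of the quantities in (\ref{R}).
\begin{lemma}\label{scale}
Let $R=R_f(t)$, $t'>0$ and $d=|t'-t|$.
\begin{description}
\item[a)] $R\le1\vee t$, and $\D_f(t,s)\ge s/\sqrt R$ for $s\ge R$. If $R>1$, then $R<t$ and $\D_f(t,R)=\sqrt R$.
\item[b)] $\D_f(t',s+d)\ge\D_f(t,s)$ for $s>0$. Consequently $\D_f(t',s)\ge s/(2\sqrt R)$ for $s\ge2(R+d)$, and $R_f(t')\le4(R+d)$.
\end{description}
\end{lemma}
Proof: With $\mu_f=-f''$, we have
\begin{equation}\label{tent}
\D_f(t,s)=\int(s-|u-t|)_+\,\mu_f(du),\qquad 0<s<t .
\end{equation}
So $\D_f(t,s)/s$ is non-decreasing and continuous in $s<t$. It tends to $\infty$ as $s\nearrow t$, which gives (a). The first claim in (b) is trivial if $s+d\ge t'$. Otherwise it follows by comparing the integrands in (\ref{tent}). The other two claims follow from the first and from (a). \qed

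\begin{proposition}\label{fixed}
Let $n\ge2$, $t>0$ and $R=R_{g_n}(t)$.
\begin{description}
\item[a)] $\|\ov G(0,t')\|_p\le C_p(R+|t'-t|)^{1/2}$ for all $t'>0$ and $p<\infty$.
\item[b)] $P(|Y_0-m|\le L)\le CL/\sqrt R$ for all $m\in\R$ and $L\ge1$.
\item[c)] For all $s>0$, we have $E[e^{-Q_s}]\le C(R/s)^2$, $\ \|Y_s-Y_0\|_2^2\le Cs$ and $\|Y_s-Y_0\|_4^4\le C(s^2+s)$.
\end{description}
\end{proposition}
Proof: a): Fix $p>2$. For $t'>0$, put $\xi=\ov G(0,t')$ and
\[
N(t')=\sup_{y>0}\,y^2P(|\xi|>y)^{2/p}<\infty .
\]
Since $p$ is arbitrary, it is enough to prove that $N(t')\le C(R+|t'-t|)$. Let $Q'_s$ be defined by (\ref{Q}) with $t'$ in place of $t$. We claim that, for $\Lambda\ge1$,
\begin{description}
\item[1)] if $\displaystyle\int_0^{t'}E[e^{-Q'_s};B]\,ds\le\Lambda P(B)^{1-2/p}$ for all events $B$, then $N(t')\le C\Lambda$.
\end{description}
Let $y>2b$. Choose a smooth odd function $\psi$ with $0\le\psi'\le1$, $\psi=0$ on $[0,y]$ and $\psi\ge y/2$ on $[2y,\infty)$. We use (\ref{ibpa}) with $t'$ in place of both $t$ and $r$, and with $\Phi(y_1,y_2)=\psi(y_1-g_n(t'))(y_2-g_n(t'))$. The second expectation on the left-hand side vanishes by independence. Hence
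\[
y^2P(|\xi|>2y)\le E[\xi\psi(\xi)]\le C\int_0^{t'}E[e^{-Q'_s};\,|\xi|>y/2]\,ds\le C\Lambda\big(4N(t')/y^2\big)^{p/2-1}.
\]
Multiplying by $y^{p-2}$, we obtain $N(t')^{p/2}\le C+C\Lambda N(t')^{p/2-1}$, where the first term accounts for $y\le2b$. This proves (1).

Let $\kappa\ge1$ be a constant to be chosen, and set
\[
\ell(t')=\kappa R+|t'-t|,\qquad M=\sup_{t'>0}N(t')/\ell(t').
\]
The hypothesis of (1) always holds with $\Lambda=1+t'$, so $M<\infty$. We now improve this choice of $\Lambda$, with constants that do not depend on $\kappa$.

Let $2\ell(t')\le s<t'$ and $\D=\D_{g_n}(t',s)$. Then $\D\ge s/(2\sqrt R)$ by Lemma \ref{scale}(b). By (\ref{EQ}), $Q'_s-\D$ is a signed sum of four centered variables. Each has the law of $\ov G(0,t'')$ for some $t''\in\{t',t'\pm s\}$, and $\ell(t'')\le2s$. If $Q'_s\le\D/2$, then one of the four is at least $\D/8$ in absolute value. Thus,
\begin{description}
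\item[2)] $\displaystyle P(Q'_s\le\D/2)\le C(Ms/\D^2)^{p/2}\le C(MR/s)^{p/2}$.
\end{description}
For every event $B$, it follows that
\begin{align*}
\int_0^{t'}E[e^{-Q'_s};B]\,ds
&\le2\ell(t')P(B)+P(B)\int_0^\infty e^{-s/(4\sqrt R)}ds+\int_0^\infty P(B)\wedge C(MR/s)^{p/2}\,ds\\
&\le C(\ell(t')+MR)\,P(B)^{1-2/p}.
\end{align*}
By (1), $N(t')\le C(\ell(t')+MR)$, and so $M\le C+CM/\kappa$. Choosing $\kappa$ large, we get $M\le C$.

\smallskip
b): We may suppose that $R>1$, so that $R<t$ and $\D_{g_n}(t,R)=\sqrt R$. Take $\varphi$ as in Lemma \ref{ibp}(b), with $\varphi'=1$ on $[m-L-b,m+L+b]$ and $|\varphi|\le CL$, and take $r=R$. Integration by parts gives
\[
\int_0^RA_x\,d\varphi(Y_x)=A_0\big(\varphi(Y_R)-\varphi(Y_0)\big)+\int_0^R\big(\varphi(Y_R)-\varphi(Y_x)\big)\,dA_x .
\]
Since $E\varphi(Y_R)=E\varphi(Y_0)$, we may replace $A_0$ by $\ov{A_0}$ when taking the expectation. Part (a) gives $\|\ov{A_0}\|_1\le C\sqrt R$. Moreover, $A$ is non-decreasing, and $A_R-A_0=Q_R$ has mean $\sqrt R$. Therefore, by (\ref{ibpb}),
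\[
cR\,P(|Y_0-m|\le L)\le CL\big(\|\ov{A_0}\|_1+E\,Q_R\big)\le CL\sqrt R .
\]

c): The first bound is trivial for $s<2\kappa R$ and for $s\ge t$. For the other values of $s$, (2) with $t'=t$ and $p=4$ gives $E[e^{-Q_s}]\le C(R/s)^2+e^{-s/(4\sqrt R)}\le C(R/s)^2$. The second bound is (\ref{ibpa}) for $\Phi=-(y_1-y_2)^2$. For $\Phi=-(y_1-y_2)^4$, the same identity gives $\|Y_s-Y_0\|_4^4\le C\int_0^s(\|Y_x-Y_0\|_2^2+1)\,dx$, whence the third bound. \qed

\subsection{Proof of Theorem \ref{law}}\label{sec:law}
It remains to replace $g_n$ by $\gamma_n$ in Proposition \ref{fixed}. For this we bound the non-random fluctuations by the random ones, a problem which goes back to \cite{Al97}. We cannot afford the usual logarithmic loss.

In this section we subtract $(z-x)E\ln K$ from each $X_k(x,z]$. This changes $g_n$ and $\gamma$ by linear functions. It does not affect $\D$, $R$ or any centered variable. By (\ref{FK}), $G(0,z)-X_n(0,z]$ is non-decreasing in $z$. Hence $g_n$ is now non-decreasing, and for $0<u\le z\le u+1$,
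\begin{equation}\label{unit}
G(0,u)\le G(0,z)+b\big(1+\#\{\text{updates at the site $n$ in }(z-1,z]\}\big).
\end{equation}
We denote by $g_n'$ the right derivative of $g_n$, and we write $R_n=R_{g_n}$.

\medskip\noindent{\it Proof of Lemma \ref{profile}}: Jensen's inequality gives
\begin{equation}\label{jensen}
0\le g_n(t)-\ln\frac{t^{n-1}}{(n-1)!}\le Ct .
\end{equation}
So $|g_n(nv)|\le Cn$ for $v$ in a compact subset of $(0,\infty)$. By concavity, $|g_n'(nv)|\le C$ on such sets as well. We have
\begin{equation}\label{comp}
Z_{1,m+n}(0,z)=\int_0^zZ_{1,m}(0,u)Z_{m+1,m+n}(u,z)\,du .
\end{equation}
Restricting this integral to $[s,s+1]$ and using Jensen's inequality, we get
\begin{equation}\label{super}
g_{m+n}(s+t+1)\ge g_m(s)+g_n(t).
\end{equation}
Thus $g_n(nv-1)$ is superadditive in $n$, and it differs from $g_n(nv)$ by $O(1)$. So the limit $\gamma$ exists and is concave. The remaining claims follow from (\ref{jensen}). \qed

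The next lemma controls a maximum over endpoints at no extra cost.
\begin{lemma}\label{block}
Let $z>0$ and $S\in\N^*$. There is a random variable $\xi\ge0$ with $\|\xi\|_4\le C(R_n(z)+S)^{1/2}$ such that, for all $j\in\{0,\dots,S\}$,
\begin{align}
G(0,z+j)&\le g_n(z)+j\,g_n'(z-S)+\xi &&\text{if }S<z,\label{right}\\
G(0,z-j)&\le g_n(z)-j\,g_n'(z+S)+\xi &&\text{if }j<z.\label{left}
\end{align}
\end{lemma}
Proof: For an integer $i$ with $|i|\le S$ and $z+i>0$, let $\xi_i$ be the maximum of $|\ov G(x,x+z+i)|$ over the integers $x\in[-S,S]$. By Proposition \ref{fixed}(c), the increments of this sequence over a distance $h\ge1$ have fourth moments at most $Ch^2$. Dyadic chaining and Proposition \ref{fixed}(a) then give $\|\xi_i\|_4\le C(R_n(z)+S)^{1/2}$. We put
\[
\xi=\xi_0+\frac2{S+1}\sum_i\xi_i .
\]
Suppose that $S<z$. By the inequality in (\ref{KM}), for $x\in\{0,\dots,S\}$,
\[
G(0,z+j)\le G(0,z)+\big[G(x,z+j)-G(x,z)\big].
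\]
The bracket has mean at most $j\,g_n'(z-S)$. Its centered part is at most $\xi_{j-x}+\xi_{-x}$. Averaging over $x$ proves (\ref{right}). For (\ref{left}), we average in the same way the inequality $G(0,z-j)\le G(0,z)+[G(x,z-j)-G(x,z)]$ over $x\in\{-S,\dots,0\}$. \qed

From now on, $J=[a,a']$ and $n$ is large.
\begin{lemma}\label{double}
For $t\in nJ$, we have $-C\le g_{2n}(2t)-2g_n(t)\le C\sqrt{R_n(t)}$.
\end{lemma}
Proof: The lower bound follows from (\ref{super}) and the bound on $g_n'$. For the upper bound, let $R=R_n(t)$, $S_0=\lceil R/4\rceil$ and $S_m=2^mS_0$.

Take $m=n$ and $z=2t-1$ in (\ref{comp}), and split the integral into the intervals $(t+j-1,t+j]$, where $j$ is an integer with $|j|<t$. Reversing the time and the order of the sites turns $\ln Z_{n+1,2n}(u,2t-1)$ into $G^*(0,2t-1-u)$, where $G^*$ is a copy of $G$. By (\ref{unit}),
\[
Z_{1,2n}(0,2t-1)\le\sum_{|j|<t}e^{H_j},\qquad H_j=G(0,t+j)+G^*(0,t-j)+\zeta_j,
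\]
where $\|\zeta_j\|_4\le C$. Note that $\|\max_{|j|\le2S}\zeta_j\|_4\le CS^{1/4}$.

For $S_m\le|j|\le2S_m$, we apply (\ref{right}) with $z=t+S_m$ to one of $G,G^*$ and (\ref{left}) with $z=t-S_m$ to the other. In both cases $S=S_m$. The two linear terms have the same slope $g_n'(t)$ and cancel. Also, $R_n(t\pm S_m)\le CS_m$ by Lemma \ref{scale}(b). So
\begin{description}
\item[1)] $H_j\le2g_n(t)-\D_{g_n}(t,S_m)+\xi^{(m)}$, where $\|\xi^{(m)}\|_4\le C2^{m/2}\sqrt R$.
\end{description}
By Lemma \ref{scale}(a), we have $\D_{g_n}(t,S_m)\ge(2^{m-2}-1)\sqrt R$.

For $|j|\le S_0$, we use Lemma \ref{block} with $z=t$ and $S=S_0$. The linear terms now add up to at most $S_0[g_n'(t-S_0)-g_n'(t+S_0)]$. If $R<4$, this is at most $C$. If $R\ge4$, then by (\ref{tent}) it is at most $\D_{g_n}(t,2S_0)\le\sqrt R$. After enlarging $\xi^{(0)}$ and the range of $j$ for $m=0$, we therefore have
\[
\ln\sum_je^{H_j}\le2g_n(t)+C\sqrt R+\ln\Big(CS_0\sum_{m\ge0}2^me^{-2^{m-3}}\Big)+\sup_{m\ge0}\big(\xi^{(m)}-2^{m-3}\sqrt R\big)_+ .
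\]
The mean of the last term is at most $\sum_m\|\xi^{(m)}\|_4^4\,(2^{m-3}\sqrt R)^{-3}\le C\sqrt R$. Finally, $g_{2n}(2t)\le g_{2n}(2t-1)+C$. \qed

\begin{lemma}\label{nonrandom}
For $t\in nJ$, we have $|\gamma_n(t)-g_n(t)|\le C\sqrt{R_n(t)}$ and $R_{\gamma_n}(t)\asymp R_n(t)$.
\end{lemma}
Proof: Let $R=R_n(t)$ and $s=\kappa R$, where $\kappa$ is a large constant. We first show that
\begin{description}
\item[1)] $R_{2^jn}(2^jt)\le C2^jR$ for all $j\ge0$.
\end{description}
If $s>an/2$, this follows from $R_{2^jn}(2^jt)\le2^jt$. Otherwise $(t\pm s)/n\in[a/2,2a']$, and we prove by induction that $R_{2^jn}(2^jt)\le2^js$. This is clear for $j=0$. If it holds for all $i<j$, then $R_{2^in}(2^i(t\pm s))\le8\cdot2^is$ for these $i$, by Lemma \ref{scale}(b). Iterating Lemma \ref{double} on the interval $[a/2,2a']$, we get
\[
2^{-j}g_{2^jn}(2^j(t\pm s))\le g_n(t\pm s)+C\sqrt s,\qquad 2^{-j}g_{2^jn}(2^jt)\ge g_n(t)-C,
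\]
with $C$ independent of $\kappa$ and $j$. Since $\D_{g_n}(t,s)\ge\sqrt{\kappa s}$, it follows that
\[
\D_{g_{2^jn}}(2^jt,2^js)\ge2^j(\sqrt\kappa-C)\sqrt s\ge\sqrt{2^js}
\]
when $\kappa$ is large. This completes the induction.

The first assertion now follows from (1), Lemma \ref{double} and
\[
\gamma_n(t)-g_n(t)=\sum_{j\ge0}2^{-j-1}\big[g_{2^{j+1}n}(2^{j+1}t)-2g_{2^jn}(2^jt)\big].
\]
Applying it on $[a/2,2a']$ and using Lemma \ref{scale}(b), we obtain
\begin{description}
\item[2)] $|\D_{\gamma_n}(t,s)-\D_{g_n}(t,s)|\le C\sqrt{R+s}$ for all $0<s\le an/2$.
\end{description}
Let $r=R_{\gamma_n}(t)$, and take $s=\kappa R$ with $\kappa$ large. If $s\le an/2$, then (2) gives $\D_{\gamma_n}(t,s)\ge(\sqrt\kappa-C)\sqrt s\ge\sqrt s$, so $r\le s$. Otherwise $r\le t\le CR$.

For the converse, we may suppose that $R>1$. Take $s=R\wedge(an/2)\ge cR$. Either $r>s$, or (2) and Lemma \ref{scale}(a) give $s/\sqrt r\le\D_{\gamma_n}(t,s)\le C\sqrt R$. In both cases $r\ge cR$. \qed

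\noindent{\it Proof of Theorem \ref{law}}: By Lemma \ref{nonrandom}, $r\asymp R:=R_n(t)$. The moment bound in (a) and the bound in (b) follow from that lemma and Proposition \ref{fixed}(a),(b).

If $R$ exceeds a large constant, then (b) with $L=c\sqrt R$ gives $V_n(v)\ge cR$. In any case, Theorem \ref{overlap}, Jensen's inequality and (\ref{EQ}) give
\[
V_n(v)\ge c\int_0^1e^{-\D_{g_n}(t,x)}dx\ge c,
\]
because $g_n'$ is bounded on $[t-1,t+1]$. Thus $V_n(v)\asymp r$.

Finally, Proposition \ref{fixed}(c) and Theorem \ref{overlap} give $V_n(v)-Cs\le\Cov(Y_0,Y_s)\le CR^2/s$. This proves (c). \qed

\subsection{Proof of Theorem \ref{cube}}\label{sec:cube}
Let $f=\gamma_n$ and $R=R_f$. The measure $\mu_f$ is the image of $\mu$ under $v\mapsto nv$. By Theorem \ref{law}, $V_n(v)\asymp R(nv)$ locally uniformly in $v$. By (\ref{tent}), for $s<nv$,
\begin{equation}\label{balls}
\tfrac s2\,\mu\big([v-\tfrac s{2n},v+\tfrac s{2n}]\big)\le\D_f(nv,s)\le s\,\mu\big([v-\tfrac sn,v+\tfrac sn]\big).
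\end{equation}

b)--d): Put $D(v,h)=\mu([v-h,v+h])/h$. If $\limsup_{h\searrow0}D(v,h)<\infty$, then (\ref{balls}) gives $R(nv)\ge cn^{2/3}$ for large $n$. If $\liminf_{h\searrow0}D(v,h)>0$, it gives $R(nv)\le Cn^{2/3}$. By the differentiation theorem for measures, the first condition holds Lebesgue-a.e. and the second holds $\mu$-a.e. Both hold under the assumption of (d).

\smallskip
a): With $J=[a,a']$, we have to prove that $\int_{nJ}R(t)^{-3/2}dt\asymp1$. Let
\[
k(t,u)=R(t)^{-2}\big(R(t)-|u-t|\big)_+ .
\]
For $t\in nJ$, (\ref{tent}) gives
\begin{description}
\item[1)] $\displaystyle\int k(t,u)\,\mu_f(du)=R(t)^{-2}\D_f(t,R(t))\asymp R(t)^{-3/2}$.
\end{description}
Indeed, there is equality if $R(t)>1$, and $1\le\D_f(t,1)\le C$ if $R(t)=1$.

We start with the lower bound. If $u\in nJ$ and $|t-u|\le R(u)/16$, then $R(u)/8\le R(t)\le5R(u)$ by Lemma \ref{scale}(b). So $k(t,u)\ge c/R(u)$. Since $R(u)\le Cn$, the set of such $t$ in $nJ$ has length at least $cR(u)$. Integrating (1), we get $\int_{nJ}R(t)^{-3/2}dt\ge c\mu(J)>0$.

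We turn to the upper bound. The times $t\in nJ$ with $R(t)>an/2$ contribute at most $Cn^{-1/2}$. For the other times, only $u\in[an/2,2a'n]$ matter in (1), and this interval has bounded $\mu_f$-measure. So it suffices to show that $\int k(t,u)\,dt\le C$ for every $u$.

Suppose that $x:=R(t)-|u-t|>0$. Then $R(u)\le8R(t)$ by Lemma \ref{scale}(b). If $x\le R(u)$, this gives $x\le3\sqrt{R(t)R(u)}$. If $x>R(u)$, the same bound follows from
\[
\sqrt{R(t)}=\D_f(t,R(t))\ge\D_f(u,x)\ge x/\sqrt{R(u)} .
\]
Therefore,
\[
k(t,u)\le3R(u)^{1/2}R(t)^{-3/2}\le3R(u)^{1/2}\big(|u-t|\vee\tfrac18R(u)\big)^{-3/2},
\]
and the integral of the right-hand side over $t$ is bounded. \qed

\subsection{Proof of Lemma \ref{ibp}}\label{sec:ibp}
{\it Step 1: the curve traced by two paths.}
Let $a$ and $a'$ be paths from $y$ to $y'$ and from $x$ to $x'$, where $y<x$ and $y'\le x'$. For a site $k$, put
\[
p(u)=\mathbf P(a_{k-1}<u\le a_k),\qquad q(u)=\mathbf P(a'_{k-1}<u\le a'_k).
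\]
Both functions vanish for large $|u|$. They are absolutely continuous, except for jumps at $u=y,x$ when $k=1$, and at $u=y',x'$ when $k=n$. Filling the jumps with straight segments, we obtain a closed curve $\Gamma_k:u\mapsto(p(u),q(u))$ in $[0,1]^2$. We claim that
\begin{equation}\label{area}
p\,dq-q\,dp\ge0\ \text{ along }\Gamma_k,\qquad
\sum_{k=1}^n\oint_{\Gamma_k}p\,dq=\theta\,\mathbf P(a\text{ and }a'\text{ meet}),
\end{equation}
where $\theta=1$ if $y'<x'$ and $\theta=1/2$ if $y'=x'$.

We have $q(u)=0$ for $u\le x$ and $p(u)=0$ for $u>y'$. For $x<u<y'$,
\[
\frac{q(u)}{p(u)}=\frac{Z(y,y')}{Z(x,x')}\cdot\frac{Z_{1,k}(x,u)}{Z_{1,k}(y,u)}\cdot\frac{Z_{k,n}(u,x')}{Z_{k,n}(u,y')} .
\]
The last two factors are non-decreasing in $u$, by the inequality in (\ref{KM}). Each added segment is radial, vertical and upward, or horizontal and leftward. So the polar angle never decreases along $\Gamma_k$, which is the first claim.

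For the second claim, let $s_k=\sgn(a'_k-a_k)$. The measure $dq$ is the law of $a'_{k-1}$ minus the law of $a'_k$. Hence
\begin{equation}\label{signs}
\oint_{\Gamma_k}p\,dq=\mathbf P(O_k,\,s_{k-1}=1)-\mathbf P(O_k,\,s_k=-1)=\tfrac12\,\mathbf E[s_{k-1}+s_k;\,O_k].
\end{equation}
In the case $k=n$, $y'=x'$, the second probability must be replaced by $1/2$, which is the contribution of the radial segment from $(1,1)$ to $(0,0)$. The right-hand side of (\ref{signs}) remains correct, because then $\mathbf P(O_n)=1$ and $s_n=0$.

Suppose that $O_k$ occurs and that the first overlap is at $j<k$. Exchange $a_i$ and $a'_i$ for $j\le i<k$. This preserves the weight of the pair, its endpoints and all the events $O_i$, and it reverses $s_{k-1}$. If instead $k$ is the first overlap, then $s_{k-1}=1$. Thus $\sum_k\mathbf E[s_{k-1};O_k]=\mathbf P(\text{meet})$. The same argument with the last overlap gives $\sum_k\mathbf E[s_k;O_k]=\sgn(x'-y')\,\mathbf P(\text{meet})$. This proves (\ref{area}).

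\medskip\noindent{\it Step 2: the measures $\pi$.}
Let $h_w(p)=\ln(1+(e^w-1)p)$. Adding an update $(k,u,w)$ to the noise changes $G(y,y')$ by $h_w(p(u))$ and $G(x,x')$ by $h_w(q(u))$. For $p,q\in[0,1]$ and $|w|\le b$,
\[
|h_w(p)|\le b,\qquad e^{-2b}w^2\le h_w'(p)h_w'(q)\le e^{2b}w^2 .
\]
For a $C^1$ function $\psi$, Stokes' formula on the cone over $\Gamma_k$ gives
\[
\oint_{\Gamma_k}\psi(h_w(p),h_w(q))\,dh_w(q)
=\oint_{\Gamma_k}\Big[\int_0^1\partial_1\psi(h_w(\tau p),h_w(\tau q))\,h_w'(\tau p)h_w'(\tau q)\,\tau\,d\tau\Big](p\,dq-q\,dp).
\]
By (\ref{area}), there is therefore a positive measure $\pi$ on $[-b,b]^2$, not depending on $\psi$, such that
\begin{equation}\label{pi}
\sum_k\int\nu(dw)\oint_{\Gamma_k}\psi(h_w(p),h_w(q))\,dh_w(q)=\int\partial_1\psi\,d\pi .
\end{equation}
Its total mass lies in $\theta\sigma^2\,\mathbf P(\text{meet})\,[e^{-2b},e^{2b}]$.

\medskip\noindent{\it Step 3: shifting the noise.}
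The function $G(r,z)-G(0,z)$ is non-decreasing in $z>r$ by (\ref{KM}). It is continuous because the common factor $e^{X_n(0,z]}$ cancels. This proves the first assertion of (b).

We treat the two identities together. In case (a), let $F_x=Y_0$ and $\Psi=\partial_2\Phi$. In case (b), let $F_x=A_x$ and $\Psi(y_1,y_2)=y_1\varphi'(y_2)$. The function $x\mapsto Y_x$ is piecewise smooth. It jumps by $-w$ when $x$ is the time of an update $(1,x,w)$, and by $w$ when $x+t$ is the time of an update $(n,x+t,w)$. It has no other jumps. Put
\[
I=\int_0^r\Psi(F_x,Y_x)\,Y_x'\,dx+\sum_{0<x\le r}\int_{Y_{x-}}^{Y_x}\Psi(F_x,y)\,dy .
\]
Then $I=\Phi(Y_0,Y_r)-\Phi(Y_0,Y_0)$ in case (a), and $I=\int_0^rA_x\,d\varphi(Y_x)$ in case (b).

The value of $G(x,x+t)$ does not change if $x$ and all the update times are shifted by the same amount. Hence, for a.e.\ $x$,
\[
Y_x'=-\sum_{(k,u,w)\,:\,x<u<x+t}\partial_uG(x,x+t),
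\]
where the sum runs over the updates and $\partial_u$ moves the time of that single update. We apply to this sum, and to the sum of the jumps, the Mecke formula \cite[Theorem 4.1]{LP18}. It states that a Poisson process $\omega$ with intensity $\lambda$ satisfies
\[
E\sum_{e\in\omega}H(e,\omega)=\int E\,H(e,\omega+\delta_e)\,\lambda(de).
\]
Let $\alpha(u)$ and $\beta(u)$ be the changes of $F_x$ and $Y_x$ caused by adding the update $(k,u,w)$. We obtain
\begin{equation}\label{mecke}
E\,I=-\int_0^rdx\;E\sum_k\int\nu(dw)\int_u\Psi\big(F_x+\alpha(u),Y_x+\beta(u)\big)\,d\beta(u).
\end{equation}
In the innermost integral, $\beta$ also runs from $0$ to $w$ at $u=x$ when $k=1$, and from $w$ to $0$ at $u=x+t$ when $k=n$. These two pieces are the contributions of the jumps of $Y$, and $\alpha$ is continuous at both places. Everything is integrable, since $\beta$ has uniformly bounded variation, $\alpha$ is bounded, and $F_x,Y_x$ have bounded moments for $x\in[0,r]$.

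\medskip\noindent{\it Step 4: conclusion.}
In case (a), the innermost integral in (\ref{mecke}) is taken along the curve $\Gamma_k$ of the paths from $0$ to $t$ and from $x$ to $x+t$. Here $\theta=1$ and $\mathbf P(\text{meet})=e^{-Q_x}$. So (\ref{pi}) gives (\ref{ibpa}).

In case (b), we have $\alpha=\alpha^r-\alpha^0$, where $\alpha^y$ is the change of $G(y,t+x)$. The term containing $F_x$ vanishes, since $\int_u d\varphi(Y_x+\beta(u))=0$. What is left of the innermost integral is
\[
\oint\alpha^r\,d\varphi(Y_x+\beta)-\oint\alpha^0\,d\varphi(Y_x+\beta)
=-\oint\varphi(Y_x+\beta)\,d\alpha^r-\oint\alpha^0\varphi'(Y_x+\beta)\,d\beta .
\]
The first integral is along the curve of the paths from $x$ and from $r$ to $t+x$. The second is along the curve of the paths from $0$ and from $x$ to $t+x$. The splitting is legitimate because the two final radial segments, on which $\alpha^r=\alpha^0=\beta$, give equal contributions to the two terms on the left.

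Paths with a common endpoint always meet, and $\theta=1/2$ for both pairs. We sum over $k$, integrate over $w$ and use (\ref{pi}). Each of the two integrals on the right then becomes at least
\[
\tfrac12e^{-2b}\sigma^2\inf_{|\beta|\le b}\varphi'(Y_x+\beta).
\]
Inserting this in (\ref{mecke}) and using the stationarity of $Y$, we obtain (\ref{ibpb}). \qed

\end{document}
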